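# Rotation, pressure and finite-time breakdown

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction and statement of main results
2. The Kelvin threshold
3. Generic breakdown
4. Material derivatives
5. Wave dynamics
6. Normal forms
7. Long-time regularity

**Abstract.** Liu and Tadmor showed that, without pressure, the Coriolis force keeps a two-dimensional flow smooth for all time when its initial gradient is sub-critical. We restore the pressure and study the rotating shallow-water equations.

If the fluid has a straight coast or an equator, the conclusion is reversed, however fast the rotation. Every disc, at any distance from the coast or equator, supports a smooth velocity field whose multiple of size $\epsilon$ breaks down within time $C/\epsilon$. In the equatorial case, breakdown occurs for an open dense set of $H^s$ data, with no restriction on their size.

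With constant rotation and no boundary, in particular on a torus, we prove that all smooth data of size $\epsilon$ stay smooth for time $c/\epsilon^2$, whatever their potential vorticity. This is $c/\epsilon$ eddy turnover times, and geostrophic balance persists throughout.

## 1. Introduction and statement of main results

Nonlinear convection steepens gradients, and a force that makes fluid particles oscillate can stop it. Liu and Tadmor [20] made this precise for the pressureless model

$$U_t+U\cdot\nabla U=2kJU,\qquad U=(u,v),\quad JU=(v,-u).$$

Its solution is globally smooth exactly when $4k\omega_0+\Gamma_0<4k^2$ everywhere. Here $\omega_0$ is the initial vorticity, with their sign convention, and $\Gamma_0$ is the squared spectral gap of $\nabla U_0$. In particular, all data with small gradient are sub-critical.

They left open the effect of the forces that this model omits. We consider the first of these, the pressure, in the rotating shallow-water equations

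$$h_t+\nabla\cdot(hU)=0,\qquad U_t+U\cdot\nabla U+\nabla h=f(y)JU. \tag{1.1}$$

Gravity and the depth at rest are normalized to one. A *solution* is a $C^1$ solution with $h>0$, and $T^*$ denotes its lifespan.

Let the fluid occupy $\Omega=\mathbb R\times I$, where $I$ is an open interval, with $v=0$ on the boundary if there is one. Let $f$ be continuous on $\bar I$. If $\phi'=-f\phi$, then

$$h-1=u=\phi(y)F(x-t),\qquad v=0$$

solves the linearized equations for every profile $F$. This is the Kelvin wave, which does not disperse. We call it *trapped* if $\phi$ can be normalized so that

$$\int_I\phi\,dy=1,\qquad M:=\sup_I f^2\phi<\infty. \tag{1.2}$$

Condition (1.2) holds in the following cases:

- the half-plane $y>0$ with $f=2k>0$;
- every channel of finite width;
- the equatorial plane $f=\beta y$ with $\beta>0$;
- $I=\mathbb R$ with $f$ bounded and $\limsup_{y\to-\infty}f<0<\liminf_{y\to\infty}f$.

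The opposite signs of $f$ follow by reflection in $x$. Condition (1.2) fails for constant $f$ on the whole plane.

**Theorem 1.1** (Kelvin threshold). *Assume (1.2). Let $(h_0-1,U_0)$ be $C^1$, with compact support in $\{x\le0\}$. For $\kappa>0$ put*

$$a_0=\kappa\int_\Omega e^{\kappa x}\phi(y)\,(h_0-1+h_0u_0),\qquad E=\frac12\int_\Omega h_0|U_0|^2+(h_0-1)^2 .$$

*If*

$$a_0>0\qquad\text{and}\qquad 4ME\le\frac{\kappa\,a_0^2}{2+a_0^{2/3}}, \tag{1.3}$$

*then*

$$T^*\le T_0:=\frac4\kappa\big(2a_0^{-1}+3a_0^{-1/3}\big).$$

*In particular, every open disc in $\Omega$ supports a function $\chi\in C_c^\infty$ such that the data $h_0=1$, $U_0=\epsilon\nabla\chi$ have lifespan at most $C/\epsilon$, for all $0<\epsilon\le1$.*

**Theorem 1.2** (Generic breakdown). *Let $\Omega=\mathbb R^2$, let $f$ be smooth and satisfy (1.2), and let $s\ge3$. Among all data with $(h_0-1,U_0)\in H^s(\mathbb R^2)$ and $\inf h_0>0$, an open dense set has finite lifespan.*

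Some comments follow.

1. For small $\epsilon$, the data $U_0=\epsilon\nabla\chi$ are sub-critical in the sense of [20]. When $f$ is constant, they also have constant potential vorticity $(f+\nabla\times U)/h$. On the whole plane they therefore give global smooth solutions, by the theorem of Cheng and Xie [10]. Theorem 1.1 shows that one straight wall, however distant, destroys small-data global regularity in this class.

2. Without rotation, the same irrotational data survive for time $c/\epsilon^2$ [23], also in a half-plane, by reflection. So near a coast rotation *shortens* the lifespan, from $\epsilon^{-2}$ to $\epsilon^{-1}$.

3. For small data, (1.3) is essentially a condition on shape, since both sides of its second inequality are quadratic in the amplitude.

4. Theorem 1.2 excludes a critical threshold of the kind found in [20]. No open set of $H^s$ data, small or large, consists of globally smooth flows.

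When there is no trapped Kelvin wave, rotation does delay breakdown. Define the *imbalance* $\mathcal I=(\nabla\cdot U,\ \nabla h-2kJU)$, which vanishes for geostrophic flows.

**Theorem 1.3** (Long-time regularity). *Let $f=2k\ne0$, and let $\Omega$ be a flat torus or $\mathbb R^2$. There are an absolute integer $N$ and constants $\epsilon_0,c,C>0$, depending only on $k$ and $\Omega$, with the following property. If*

$$\|(h_0-1,U_0)\|_{H^{N+1}}\le\epsilon\le\epsilon_0,$$

*then the solution remains in $H^{N+1}$ for $0\le t\le c\epsilon^{-2}$. On this interval,*

$$\|(h-1,U,\nabla h,\nabla\times U)\|_{L^\infty}\le C\epsilon,\qquad \|\mathcal I(t)\|_{L^2\cap L^\infty}\le C\big(\|\mathcal I(0)\|_{H^N}+\epsilon^2\big).$$

No condition is imposed on the potential vorticity, and no dispersive decay is used. The vortical part of the flow turns over in time $1/\epsilon$, and its higher Sobolev norms may grow rapidly after that. The proof uses no bound on the gradient of the potential vorticity. In the scaling where the Rossby and Froude numbers both equal $\epsilon$, the theorem gives lifespan $c/\epsilon$ for arbitrary smooth data of order one.

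We now place these results among earlier ones. With pressure and constant rotation, Cheng and Tadmor [9] obtained a logarithmically long lifespan when rotation dominates the pressure. Global small solutions are known for constant potential vorticity [8, 10]. Breakdown is known for large data or short pulses [7, 8, 17].

For general potential vorticity, the singular-limit theory [1, 15] reaches the time $1/\epsilon$, up to a slowly growing factor. Related systems meet the same barrier: the lifespan obtained in [16, 19] is the inverse size of the vorticity, and the $\epsilon^{-2}$ lifespan of [12] requires potential vorticity of size $\epsilon^2$.

The steepening of coastal and equatorial Kelvin waves was predicted by Bennett [4] and Boyd [5] from asymptotic models. The equatorial asymptotics were justified in [14]. We know of no earlier proof that this steepening leads to breakdown in the full equations.

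Theorem 1.1 is proved by the moment method of Sideris [22], with an exponential weight as in [25]. What we add is the Kelvin weight, together with the observation that the conserved energy controls the indefinite term that this weight creates.

The proof of Theorem 1.3 combines three known ideas:

- regularity of the flow along particle paths [6];
- estimates that lose regularity under a log-Lipschitz velocity [2, 11];
- normal forms and modified energies [13, 18, 21].

It also uses an exact form of the fact that vortical modes act on gravity waves only as catalysts [15, 24].

Three questions are not settled here. We do not describe the singularity in Theorem 1.1. We do not prove that the exponent $2$ in Theorem 1.3 is optimal. We do not decide whether small data with nonconstant potential vorticity can break down on the whole plane when $f$ is constant.

## 2. The Kelvin threshold

Put $r=2(\sqrt h-1)$ and $Z=(r,U)$. Then (1.1) becomes the symmetric system

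$$Z_t=L_1Z+fL_0Z+A(Z)Z, \tag{2.1}$$

where

$$L_1Z=-(\nabla\cdot U,\nabla r),\qquad L_0Z=(0,JU),\qquad A(Z)=-U\cdot\nabla+\tfrac r2L_1 .$$

**Lemma 2.1.** *Let $Z,\tilde Z$ be solutions on $[0,T]$ with $|\tilde U|+\tilde h^{1/2}\le\lambda$. If their data agree on $\Omega\cap B(z,\lambda T)$, then $Z(T,z)=\tilde Z(T,z)$.*

*Proof.* The difference $Z'=(r',U')$ solves a linear symmetric system with principal part $L_1+A(\tilde Z)$. Its zero-order coefficients are bounded on the backward cone of slope $\lambda$. The energy flux is $\frac12\tilde U|Z'|^2+\tilde h^{1/2}r'U'$. This is at most $\frac\lambda2|Z'|^2$ in magnitude, and it is tangent to the walls. Gronwall's inequality on the sections of the cone gives $Z'=0$. ∎

*Proof of Theorem 1.1.* Compare the solution with the rest state in Lemma 2.1. At time $t$, it is at rest outside a compact subset of $\{x\le t\}$. In particular, $E$ is conserved. Set

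$$w=\kappa e^{\kappa(x-t)}\phi(y),\qquad a(t)=\int w\,(h-1+hu),\qquad \sigma^2=\int w\,\big(hu^2+(h-1)^2\big).$$

The measure $w\,dx\,dy$ has mass one on $\{x\le t\}$. We use the mass equation and the momentum equation

$$(hu)_t+\big(hu^2+\tfrac12(h^2-1)\big)_x+(huv)_y=fhv .$$

Since $w_x=-w_t=\kappa w$ and $w_y=-fw$, and since $v=0$ on the walls, integration by parts cancels every linear term, including the Coriolis term. What remains is

$$a'=\int w\Big[\kappa hu^2+\frac\kappa2(h-1)^2-f\,huv\Big]\ \ge\ \frac\kappa2\sigma^2-\frac1{2\kappa}\int wf^2hv^2. \tag{2.2}$$

On the support we have $wf^2\le\kappa M$, so the last term is at most $ME$ in magnitude.

Two applications of the Cauchy–Schwarz inequality give

$$a^2\le\sigma^2\int_{x\le t}w\,(1+h)\le\sigma^2(2+\sigma).$$

Treating the cases $\sigma\le a^{2/3}$ and $\sigma>a^{2/3}$ separately, we find that for $a>0$,

$$\sigma^2\ge\Psi(a):=\frac{a^2}{2+a^{2/3}} .$$

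The function $\Psi$ is increasing. By (1.3), $a$ therefore increases and satisfies $a'\ge\frac\kappa4\Psi(a)$. Since $a$ is finite as long as the solution exists,

$$T^*\le\frac4\kappa\int_{a_0}^\infty\frac{da}{\Psi(a)}=T_0 .$$

For the last assertion, translate the disc so that its center lies on $x=0$. Take

$$\chi=-\kappa^{-1}b(\kappa x)g(y),$$

where $b,g\ge0$ are nonzero smooth functions, $b$ is supported in $(-1,0)$, and $g$ is supported near the center of the disc. For large $\kappa$, the support of $\chi$ lies in the disc. We have

$$a_0=c_1\epsilon,\qquad c_1=\int e^\tau b(\tau)\,d\tau\int\phi g\,dy>0,\qquad E\le c_2\epsilon^2/\kappa,$$

with $c_1,c_2$ independent of $\kappa\ge1$. Fix $\kappa$ so large that $4Mc_2\le\kappa^2c_1^2/(2+c_1^{2/3})$. Then (1.3) holds for all $0<\epsilon\le1$, and $T_0\le C/\epsilon$. ∎

## 3. Generic breakdown

In this section $\Omega=\mathbb R^2$ and $f$ is smooth. We write $d=(h_0-1,U_0)$ for a datum.

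**Lemma 3.1.** *Let $d^*\in C_c^\infty$ satisfy the hypotheses of Theorem 1.1, with constants $a_0,E,T_0$. There are $\rho,\delta>0$ such that every datum with $\|d-d^*\|_{H^3(B_\rho)}<\delta$ has lifespan at most $3T_0$.*

*Proof.* Put $T=3T_0$, let $d^*$ be supported in $B_R$, and take $\rho=R+4T+2$. Multiply $d-d^*$ by a fixed cutoff that equals one on $B_{\rho-1}$ and is supported in $B_\rho$. For small $\delta$, the local theory for (2.1) gives a solution $\tilde Z$ on $[0,T]$ with this datum. It is supported in a fixed ball and is $O(\delta)$ in $C^1$.

Suppose that $d$ has a solution $Z$ on $[0,T]$. By Lemma 2.1, $Z=\tilde Z$ on the annulus $R+2T<|z|<R+2T+1$. Replace $Z$ by $\tilde Z$ beyond this annulus. The result is a compactly supported solution with energy $E+O(\delta)$. Its datum differs from that of $\tilde Z$ only on the support of $d^*$. By Lemma 2.1 again, it equals $\tilde Z$ for $x>t+\delta'$, where $\delta'=O(\delta)$.

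Repeat the proof of Theorem 1.1 with $w=\kappa e^{\kappa(x-t-\delta')}\phi$. The region $x>t+\delta'$ contributes $O(\delta)$ to $a$ and to the right side of (2.2). For a suitable $C$, the function $b=a-C\delta$ therefore satisfies, while it is positive,

$$b'\ge\frac\kappa2\Psi(b)-ME-O(\delta),\qquad b(0)=a_0+O(\delta).$$

For small $\delta$, (1.3) gives $b'\ge\frac\kappa8\Psi(b)$. Then $b$ becomes infinite by time $2T_0+o(1)<T$, a contradiction. ∎

*Proof of Theorem 1.2.* Take the union of the open sets of Lemma 3.1 over all $d^*=(0,\epsilon\nabla\chi)$, $0<\epsilon\le1$, and over their translates in $x$. This union is open in $H^s$.

To see that it is dense, fix a datum $d$ and choose $\epsilon$ so that $\|d^*\|_{H^s}$ is as small as we like. This fixes $\rho$ and $\delta$. Now translate $d^*$ and $B_\rho$ so far that $d$ has $H^3$ norm less than $\delta$ on the translated ball. Then $d$ plus the translate of $d^*$ lies in the union. ∎

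## 4. Material derivatives

The rest of the paper proves Theorem 1.3. By rescaling and reflection we take $f=1$. With $D=\partial_t+U\cdot\nabla$ and $L=L_1+L_0$, equation (2.1) reads

$$DZ=LZ+\tfrac r2L_1Z. \tag{4.1}$$

We identify Fourier multipliers with their symbols, and write $S^m$ for the usual class of symbols of order $m$. On a torus, frequency integrals are sums.

**The linear operator.** Let $\Lambda=(1-\Delta)^{1/2}$, and let $\theta(Z)=\nabla\times U-r$ be the linear potential vorticity. The operator $L$ is skew-adjoint, its symbol has eigenvalues $0,\pm i\Lambda$, and $\theta(LZ)=0$. The orthogonal projection onto its kernel is

$$\Pi_0Z=\mathcal G\theta(Z):=(\psi,\nabla^\perp\psi),\qquad \psi=-\Lambda^{-2}\theta(Z),\qquad\nabla^\perp=(-\partial_y,\partial_x).$$

Put

$$\Pi=I-\Pi_0,\qquad L^{-1}=-\Lambda^{-2}L,\qquad \Pi_\pm=\tfrac12(\Pi\mp i\Lambda^{-1}L).$$

The projections belong to $S^0$, while $L^{-1},\mathcal G\in S^{-1}$. We have $L\Pi_\pm=\pm i\Lambda\Pi_\pm$ and $I=L^{-1}L+\mathcal G\theta$.

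**The differentiated equations.** Write $Z_n=(r_n,U_n)=D^nZ$. From $[D,\partial_i]=-\partial_iU\cdot\nabla$, induction gives

$$D^n\partial_ig=\partial_iD^ng-\sum_{j=0}^{n-1}\binom n{j+1}\partial_iU_j\cdot\nabla D^{n-1-j}g+\cdots. \tag{4.2}$$

The dots stand for products $\nabla U_{j_1}\cdots\nabla U_{j_{m-1}}\nabla D^{j_m}g$ with $m\ge3$ and $\sum(j_i+1)=n+1$.

Taking the curl of the momentum equation gives $\nabla\times U_1=-\nabla\cdot U$. Hence $\theta(Z_1)=\frac r2\nabla\cdot U$, and

$$Z_{n+1}=LZ_n+F_n,\qquad \theta(Z_n)=H_n\quad(n\ge1), \tag{4.3}$$

where

$$F_n=\tfrac12D^n(rL_1Z)+[D^n,L_1]Z,\qquad H_n=\tfrac12D^{n-1}(r\nabla\cdot U)+[\nabla\times,D^{n-1}]U_1 .$$

The potential vorticity itself does not appear in $H_n$.

Assign *index* $j$ to $r_j$ and to $\nabla Z_j$. Assign *weight* $j$ to $r_j$ and weight $j+1$ to $\nabla Z_j$. Then $F_n$ and $H_n$ are sums of monomials of degree at least two and total weight at most $n+1$. Each monomial has at most one undifferentiated factor $r_j$. The only factor of weight $n+1$ occurs in the term $\frac r2L_1Z_n$ of $F_n$. A monomial whose factors all have index zero has degree at least $n+1$.

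**The bootstrap.** Fix a large integer $N\ge9$, to be specified in Section 6. Let $s=s(t)\in[-\frac12,-\frac13]$, and put $p_n=2(N-1)/(n+1)$. Define

$$\mathcal X_n=H^1\cap W^{1,p_n},\qquad \mathcal Y_n=L^2\cap L^{p_n}\qquad(0\le n\le N-2),$$

$$\mathcal X_{N-1}=H^{1+s},\qquad \mathcal Y_{N-1}=\mathcal X_N=H^s .$$

Then $\mathcal X_{n+1}\subset\mathcal Y_n$, and multipliers in $S^{-1}$ map $\mathcal Y_n$ to $\mathcal X_n$.

Let $\mu_0=\|\mathcal I(0)\|_{H^N}$. For a large constant $K$, set

$$\delta=K\epsilon,\qquad \mu=K(\mu_0+\delta^2),\qquad s(t)=-\tfrac13-C_*\delta^2t .$$

We take $\epsilon$ so small that $K\delta\le1$, and hence $\delta^2\le\mu\lesssim\delta$. Implicit constants never depend on $K$ or $C_*$. We assume that the solution belongs to $C([0,T];H^{N+1})$, that $s(T)\ge-\frac12$, and that on $[0,T]$,

$$\|\theta(Z)\|_{L^2\cap L^\infty}+\|Z\|_{\mathcal X_0}\le\delta,\qquad \sum_{n=1}^N\|Z_n\|_{\mathcal X_n}\le\mu. \tag{4.4}$$

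A factor of weight $w\in[1,N-1]$ then lies in $L^2\cap L^{2(N-1)/w}$, and $r$ is bounded. Hölder's inequality gives the following rule.

**(P)** *Consider a monomial whose factors all have weight at most $N-1$. If its total weight is at most $n+1\le N-1$, it is bounded in $\mathcal Y_n$. If its total weight is at most $N+1$, it is bounded in $H^{-1/4}$. A factor of index zero contributes $\delta$ to the bound, and any other factor contributes $\mu$.*

The second statement uses $L^p\subset H^{-1/4}$ for $\frac85\le p\le2$.

Define the geostrophic part, the top-order wave and its smooth version by

$$G=(\psi,U_G)=\Pi_0Z,\qquad W=\Pi Z_N,\qquad V=L^{-N}W .$$

Write $\|g\|=\|\Lambda^sg\|_{L^2}$.

**Lemma 4.1.** *Under (4.4):*

*(i) $\|Z_n-L^nV\|_{\mathcal X_n}\lesssim\delta\mu$ for $2\le n\le N$, and $\|Z_1-LV\|_{\mathcal X_1}\lesssim\delta^2$.*

*(ii) $Z=G+V+R$, with $\|R\|_{H^2\cap C^{7/4}}\lesssim\delta^2$.*

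*(iii) $\|\theta(Z)\|_{L^2\cap L^\infty}\lesssim\epsilon+\delta^2$. Moreover, $\|\psi\|_{C^2_*}\lesssim\delta$ and $\|\partial_t\psi\|_{C^1_*}\lesssim\delta^2$, where $C^m_*=B^m_{\infty,\infty}$.*

*Proof.* By (P), $F_n$ and $H_n$ are $O(\delta\mu)$ in $\mathcal Y_n$ for $2\le n\le N-1$, and $O(\delta^2)$ for $n=1$. The one term not covered by (P) is $rL_1Z_{N-1}$. For it we use that multiplication by $r\in C^{3/4}$ is bounded on $H^s$.

Now $Z_N-W=\Pi_0F_{N-1}$, and for $1\le n\le N-1$,

$$Z_n-L^nV=L^{-1}\big(Z_{n+1}-L^{n+1}V-F_n\big)+\mathcal GH_n. \tag{4.5}$$

Downward induction proves (i).

Next, $R=L^{-1}(Z_1-LV-\frac r2L_1Z)$. Since $L_1Z=(Z_1-L_0Z)/(1+\frac r2)$ and $\mathcal X_1$ is an algebra, the bracket is $O(\delta^2)$ in $\mathcal X_1$. The embedding $W^{2,N-1}\subset C^{7/4}$ proves (ii).

The potential vorticity $q=(1+\nabla\times U)/h$ satisfies $Dq=0$. Thus $\|q-1\|_{L^\infty}$ and $\int h(q-1)^2$ are conserved. Statement (iii) follows from

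$$\theta=(q-1)h+\tfrac14r^2,\qquad \theta_t=-\nabla\cdot(\theta U)-\tfrac12r\nabla\cdot U .$$

Here $\nabla\cdot U=-r_1/(1+\frac r2)$ is $O(\delta)$ in $L^\infty$. ∎

Since $\|L^nV\|_{\mathcal X_n}\lesssim\|W\|$, it remains to bound $\|W\|$.

## 5. Wave dynamics

The velocity $U_G$ is only log-Lipschitz, so our estimates will lose one logarithm. We measure this loss with the norms

$$\|g\|_\pm=\|\Lambda^s(1+\log\Lambda)^{\pm1/2}g\|_{L^2},\qquad Y=\|W\|_++\mu .$$

Note that $\|g\|_+\lesssim\|g\|_{H^{-1/4}}$.

Let $P_j$, $j\ge0$, be real radial Littlewood–Paley multipliers with $\sum P_j^2=I$. They are supported in $2^{j-1}\le|\xi|\le2^{j+1}$ for $j\geq1$, and in $|\xi|\le2$ for $j=0$. Let $S_j$ be a smooth cutoff equal to one on $|\xi|\le2^j$ and supported in $|\xi|\le2^{j+1}$. Put

$$[Z]=\|Z\|_{C^1_*}+\|(\nabla r,\nabla\cdot U)\|_{C^{3/4}} .$$

Lemma 4.1 gives $[Z]+[G]+[V]\lesssim\delta$.

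**Lemma 5.1.** *Uniformly for $s\in[-\frac12,-\frac13]$:*

*(i) Multiplication by a $C^{3/4}$ function is bounded for $\|\cdot\|$ and $\|\cdot\|_\pm$.*

*(ii) $|\langle\Lambda^{2s}A(R)g,g\rangle|\lesssim\|R\|_{C^{7/4}}\|g\|^2$.*

*(iii) $\|\partial_iU\cdot\nabla g\|_-\lesssim[Z]\,\|\Lambda g\|_+$.*

*(iv) For $p\in S^0$,*

$$P_jp\,A(Z)g=-(S_{j-3}U)\cdot\nabla P_jp\,g+\tfrac12(S_{j-3}r)P_jp\,L_1g+e_j,$$

*where $\sum_j2^{2js}(1+j)^{-1}\|e_j\|_{L^2}^2\lesssim[Z]^2\|g\|_+^2$.*

*Proof.* Statements (i) and (ii) are the standard product and commutator estimates [3, Chapter 2]. For (iii) and (iv), normalize $[Z]=1$. Let $2^j$ be the output frequency and $2^l$ the frequency of $g$. We bound the corresponding block as an operator on $L^2$, acting on $\Lambda g$ in (iii) and on $g$ in (iv).

If $|j-l|\le3$, the bound is $\|\nabla S_{j+6}Z\|_{L^\infty}\lesssim1+j$. In (iv) this follows from the usual kernel estimate for a commutator.

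If $l<j-3$, the coefficient has frequency $\sim2^j$, and the bound is $O(1)$. The Sobolev weights then give a factor $2^{-(j-l)/3}$.

If $l>j+3$, the coefficient has frequency $\sim2^l$. Use $b\cdot\nabla g=\nabla\cdot(bg)-g\nabla\cdot b$, with $b=\partial_iU$ or $b=U$, and use $r\in C^{7/4}$. The bound is $2^{j-l}+2^{-3l/4}$. With the weights, this is $O(2^{-(l-j)/4})$.

Schur's test completes the proof. ∎

For a vector field $b$ and a state $Z'=(r',U')$, we have

$$[b\cdot\nabla,L_1]Z'=\Big(\sum_i\partial_ib\cdot\nabla U_i',\ \ (\partial_ib\cdot\nabla r')_{i=1,2}\Big). \tag{5.1}$$

In this formula $U'_i$ denotes a component. Let $\rho$ be the scalar component of $W$, and let $\zeta$ be the vector component of $L^{-1}W$. Define

$$\mathcal C_GW=\tfrac12\rho L_1G+N[U_G\cdot\nabla,L_1]L^{-1}W+[\zeta\cdot\nabla,L_1]G .$$

**Lemma 5.2.** *The wave $W$ satisfies*

$$W_t=LW+\Pi\big(A(Z)+\mathcal C_G+\mathcal C_V\big)W+\mathcal R,\qquad\|\mathcal R\|_-\lesssim\delta^2Y. \tag{5.2}$$

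*Here $\mathcal C_VW$ is a finite sum of products $(p_1V)(p_2W)$, where $p_1$ is a differential operator of order at most $N/2+1$ and $p_2\in S^0$.*

*Moreover, for $\sigma=\pm$, the pieces $W_j^\sigma=P_j\Pi_\sigma W$ satisfy*

$$\partial_tW_j^\sigma=i\sigma\Lambda W_j^\sigma+\mathcal P_j^\sigma W_j^\sigma+e_j^\sigma,\qquad \mathcal P_j^\sigma=-(S_{j-3}U)\cdot\nabla+\tfrac{i\sigma}2(S_{j-3}r)\Lambda, \tag{5.3}$$

*with $\sum_j2^{2js}(1+j)^{-1}\|e_j^\sigma\|_{L^2}^2\lesssim\delta^2Y^2$.*

*Proof.* By (P) and Lemma 5.1(i),

$$\|F_{N-1}\|_++\|H_{N-1}\|_+\lesssim\delta\|\Lambda Z_{N-1}\|_++\delta\mu .$$

Insert this in $Z_{N-1}-L^{-1}W=-L^{-1}F_{N-1}+\mathcal GH_{N-1}$ and absorb the first term. We obtain

$$\|\Lambda Z_{N-1}\|_+\lesssim Y,\qquad\|\Lambda(Z_{N-1}-L^{-1}W)\|_+\lesssim\delta Y. \tag{5.4}$$

In $H_N$, a factor of weight $N$ occurs only in $r\nabla\cdot U_{N-1}$ and in terms of the form $\partial_iU\cdot\nabla U_{N-1}$. Hence (P), Lemma 5.1 and (5.4) give $\|H_N\|_-\lesssim\delta Y$. Since $Z_N-W=\mathcal GH_N$,

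$$\|A(Z)(Z_N-W)\|_-\lesssim\delta^2Y. \tag{5.5}$$

By (4.2) and (4.3),

$$\partial_tZ_N=LZ_N+A(Z)Z_N+F^{(2)}+F^{(3)},$$

where $F^{(3)}$ collects the monomials of degree at least three, and

$$F^{(2)}=\frac12\sum_{j=1}^N\binom Njr_jL_1Z_{N-j}+\sum_{j=0}^{N-1}\binom N{j+1}[U_j\cdot\nabla,L_1]Z_{N-1-j}.$$

By (5.1), every term of $F^{(2)}$ that contains a factor of weight $N$ is of one of two kinds. Either that factor is multiplied by a $C^{3/4}$ function, or the term has the form in Lemma 5.1(iii).

The monomials of $F^{(3)}$ containing a factor of weight $N$ are multiples by $r$ of the terms $j=0$ and $j=N-1$ in the second sum. All its other monomials are covered by (P). Therefore $\|F^{(3)}\|_-\lesssim\delta^2Y$.

In $F^{(2)}$, replace $Z$ by $G+V$, and replace $Z_j$ by $L^jV$ for $j\ge1$. In each product, the factor of larger index has index at least two. By Lemma 4.1, (P), Lemma 5.1 and (5.4), the total error is $O(\delta^2Y)$ in $\|\cdot\|_-$.

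The terms containing $G$ now add up to $\mathcal C_GW$. In each remaining product, write the factor of larger index through $L^jV=L^{j-N}W$. This defines $\mathcal C_VW$. Applying $\Pi$ and using (5.5) proves (5.2).

Finally, $\|(\mathcal C_G+\mathcal C_V)W\|_-\lesssim\delta Y$ by Lemma 5.1. Thus (5.3) follows from Lemma 5.1(iv) and $\Pi_\sigma L_1=i\sigma\Lambda\Pi_\sigma-\Pi_\sigma L_0$. ∎

Put

$$m=\Lambda^{2s},\qquad \mathcal Q_G=A(G)+\mathcal C_G,\qquad \mathcal Q_V=A(V)+\mathcal C_V .$$

Lemma 4.1(ii), Lemma 5.1(ii) and (5.2) give

$$\frac d{dt}\|W\|^2=2\dot s\,\langle m\log\Lambda\,W,W\rangle+2\langle m(\mathcal Q_G+\mathcal Q_V)W,W\rangle+O(\delta^2Y^2). \tag{5.6}$$

The first term on the right will absorb the logarithm in the last. The middle term is only of first order in $\delta$, and it must be removed.

## 6. Normal forms

Waves of equal frequency interact resonantly with $G$. The next identity shows that this resonance does not change their energy.

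**Lemma 6.1.** *Let $\mathcal M$ be the symmetric matrix with*

$$\mathcal MW\cdot W=\tfrac12\psi|W|^2+\rho\,w\cdot U_G,\qquad W=(\rho,w).$$

*Put $\beta W=N\,U_G\cdot\nabla L^{-1}W+\zeta\cdot\nabla G-\mathcal MW$. Then*

$$\Pi(\mathcal Q_G+\mathcal Q_G^*)\Pi=\Pi[\beta+\beta^*,L]\Pi .$$

*Proof.* It suffices to show that $\langle\mathcal Q_GW,W\rangle=\langle[\beta,L]W,W\rangle$ for every real $W=\Pi W\in H^1$.

The transport term in $A(G)$ contributes zero, because $\nabla\cdot U_G=0$. The terms $\frac12\psi L_1W$ and $\frac12\rho L_1G$ contribute $\pm\frac12\int\rho\,w\cdot\nabla\psi$, and so they cancel.

Since $L_0$ commutes with transport operators,

$$[U_G\cdot\nabla,L_1]L^{-1}=[U_G\cdot\nabla L^{-1},L].$$

Put $\mathcal ZW=\zeta\cdot\nabla G$. Since $LG=0$,

$$[\zeta\cdot\nabla,L_1]G=-L\mathcal ZW=[\mathcal Z,L]W-w\cdot\nabla G .$$

It remains to prove that $\langle w\cdot\nabla G,W\rangle=\langle[\mathcal M,L]W,W\rangle$. The right side is the derivative of $\langle\mathcal MW,W\rangle$ along the linear flow $\dot\rho=-\nabla\cdot w$, $\dot w=Jw-\nabla\rho$. Along this flow,

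$$\Big(\tfrac12\int\psi|W|^2\Big)^{\textstyle\cdot}=\int\rho\,w\cdot\nabla\psi,\qquad\Big(\int\rho\,w\cdot U_G\Big)^{\textstyle\cdot}=\int(\rho Jw-w\nabla\cdot w)\cdot U_G .$$

The condition $W=\Pi W$ means $\nabla\times w=\rho$. Hence $w\cdot\nabla w=\nabla\frac12|w|^2-\rho Jw$, and the last integral equals $\int(w\cdot\nabla U_G)\cdot w$. The two derivatives add up to $\langle w\cdot\nabla G,W\rangle$. ∎

**Admissible corrections.** Call a matrix symbol $b(\xi,\xi')$ *$(j,l)$-normalized* if

$$|\partial_\xi^\alpha\partial_{\xi'}^{\alpha'}b|\lesssim2^{-j|\alpha|-l|\alpha'|}\qquad(|\alpha|,|\alpha'|\le4)$$

on the support of $P_j(\xi)P_l(\xi')$. For a function $a(x)$, let $B=\mathrm{Op}(a,b)$ be the operator with Fourier kernel

$$\hat a(\xi-\xi')\,b(\xi,\xi')\,P_j(\xi)P_l(\xi').$$

By Fourier inversion, $B$ is an integrable superposition of operators of the form translation, multiplication by $a$, translation. The two translations have mean lengths $O(2^{-j})$ and $O(2^{-l})$. Thus $\|B\|_{L^2\to L^2}\lesssim\|a\|_\infty$.

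When $|j-l|\le3$, we also have the operator bounds

$$\|[B,g]\|\lesssim2^{-j}\|\nabla g\|_\infty\|a\|_\infty,\qquad\|[B,\nabla]\|+\|[B,\Lambda]\|\lesssim\|\nabla a\|_\infty. \tag{6.1}$$

The last one follows from

$$\Lambda(\xi)-\Lambda(\xi')=(\xi-\xi')\cdot\frac{\xi+\xi'}{\Lambda(\xi)+\Lambda(\xi')}.$$

An *admissible form of size $\nu$* is a sum

$$\mathcal B(W,W)=\sum_{j,l,\sigma,\sigma'}2^{(j+l)s}\big\langle\mathrm{Op}(a,b)W_l^{\sigma'},W_j^\sigma\big\rangle .$$

There are boundedly many terms for each $(j,l,\sigma,\sigma')$, and each term is of one of two types:

- **(S)** $\ \|a\|_\infty\lesssim\nu\,(1+\min(j,l))\,2^{-\max(j,l)}\,2^{-|j-l|/3}$;
- **(D)** $\ |j-l|\le3$, $\ \sigma=\sigma'$, $\ \|a\|_\infty\lesssim\nu$ and $\|\nabla a\|_\infty\lesssim\nu(1+j)$.

**Lemma 6.2.** *An admissible form of size $\nu$ satisfies $|\mathcal B(W,W)|\lesssim\nu\|W\|^2$ and*

$$|\mathcal B(W_t-LW,W)+\mathcal B(W,W_t-LW)|\lesssim\nu\delta Y^2 .$$

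*Proof.* Every block has norm $\lesssim\nu2^{-|j-l|/3}$. Schur's test gives the first bound, and it also bounds the contribution of the errors $e_j^\sigma$ in (5.3).

On functions of frequency $2^j$, the operator $\mathcal P_j^\sigma$ has norm $\lesssim\delta2^j$. This suffices for terms of type (S).

A term of type (D) contributes $\langle(B\mathcal P_l^\sigma+\mathcal P_j^{\sigma*}B)W_l^\sigma,W_j^\sigma\rangle$. Write

$$B\mathcal P_l^\sigma+\mathcal P_j^{\sigma*}B=[B,\mathcal P_l^\sigma]+(\mathcal P_l^\sigma-\mathcal P_j^\sigma)B+(\mathcal P_j^\sigma+\mathcal P_j^{\sigma*})B .$$

At frequency $2^j$, both brackets on the right are $O(\delta)$, since $[Z]\lesssim\delta$. By (6.1) and $\|\nabla S_jZ\|_\infty\lesssim\delta(1+j)$, the commutator is $O(\nu\delta(1+j))$. Summation gives $\nu\delta\|W\|_+^2$. ∎

Write $\mathcal B^L(W)=\mathcal B(LW,W)+\mathcal B(W,LW)$. Passing from $\mathcal B$ to $\mathcal B^L$ multiplies the symbol of a block by $i(\sigma'\Lambda(\xi')-\sigma\Lambda(\xi))$.

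**Lemma 6.3** (Waves and vortices). *There is an admissible form $\mathcal B_G$ of size $\delta$, linear in $G$, such that*

$$\mathcal B_G^L(W)=-2\langle m\mathcal Q_GW,W\rangle,\qquad|\mathcal B_{G_t}(W,W)|\lesssim\delta^2\|W\|_+^2 .$$

*Proof.* Put $\eta=\xi-\xi'$. By (5.1), the Fourier kernel of $\mathcal Q_G$ is $\hat\psi(\eta)Q(\xi,\xi')$, where

$$Q=\xi\wedge\xi'+\tfrac12L(\xi')+(\xi\wedge\xi')\,\eta\cdot q_1(\xi')+\eta\cdot q_2(\xi')-\tfrac12L_0 .$$

Here $q_1\in S^{-1}$, $q_2\in S^0$, and $\xi\wedge\xi'=\eta\wedge\xi'$. Decompose the cubic form into blocks, with output $(j,\sigma)$ and input $(l,\sigma')$. We divide each block by $-i(\sigma'\Lambda(\xi')-\sigma\Lambda(\xi))$.

*Case 1: $|j-l|\ge4$.* Let $n=\max(j,l)$. Only the part $\psi_n$ of $\psi$ at frequency $\sim2^n$ enters. The symbol $2^{-j-n}Q$ is normalized, and the divisor has size $2^n$. We may therefore take $a=2^{(j-l)s+j}\psi_n$. Since $-\frac12\le s\le-\frac13$, Lemma 4.1(iii) gives

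$$\|a\|_\infty\lesssim\delta\,2^{-n}2^{-|j-l|/3},\qquad\|a_t\|_\infty\lesssim\delta^22^{-|j-l|/3}.$$

The block is of type (S).

*Case 2: $|j-l|\le3$ and $\sigma\ne\sigma'$.* The first two terms of $Q$ act as scalars on the range of $\Pi_{\sigma'}(\xi')$. Moreover,

$$\Pi_\sigma(\xi)\Pi_{\sigma'}(\xi')=\big(\Pi_\sigma(\xi)-\Pi_\sigma(\xi')\big)\Pi_{\sigma'}(\xi').$$

This is $2^{-j}\eta$ times a normalized symbol, as one sees by applying the mean value formula to a dyadic cutoff of $\Pi_\sigma$. Hence $\Pi_\sigma Q\Pi_{\sigma'}$ is a sum of terms $\eta^\alpha b$, with $|\alpha|\le2$ and $b$ normalized.

The divisor has size $2^j$, so we may take $a=2^{-j}\partial^\alpha S_{j+6}\psi$. The block is of type (S), and $\|a_t\|_\infty\lesssim\delta^2$.

*Case 3: $|j-l|\le3$ and $\sigma=\sigma'$.* This collection of blocks is invariant under adjoints and under complex conjugation. On it we may therefore replace $2m\mathcal Q_G$ by

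$$[m,\mathcal Q_G]+(\mathcal Q_G+\mathcal Q_G^*)m .$$

By Lemma 6.1, the quotient has symbol

$$-i\sigma\,\frac{m(\xi)-m(\xi')}{\Lambda(\xi)-\Lambda(\xi')}\,Q-(\beta+\beta^*)\,m(\xi').$$

Here $\beta+\beta^*$ stands for its Fourier kernel with $\hat\psi$ factored out. The divided difference equals

$$2s\int_0^1\big(\tau\Lambda(\xi)+(1-\tau)\Lambda(\xi')\big)^{2s-1}d\tau,$$

which is $2^{2js-j}$ times a normalized symbol. Both $2^{-j}Q$ and $\beta+\beta^*$ are sums of terms $\eta^\alpha b$, with $|\alpha|\le1$ and $b$ normalized.

We may thus take $a=\partial^\alpha S_{j+6}\psi$ with $|\alpha|\le1$. The block is of type (D), and $\|a_t\|_\infty\lesssim\delta^2(1+j)$.

The three bounds on $a_t$ give the estimate for $\mathcal B_{G_t}$. ∎

**Lemma 6.4** (Waves and waves). *For $N$ larger than an absolute constant, there is a form $\mathcal B_V$, linear in $V=\Pi V$, such that*

$$\mathcal B_V^L(W)+\mathcal B_{LV}(W,W)=-2\langle m\mathcal Q_VW,W\rangle .$$

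*It is a superposition of admissible forms of total size $\lesssim\|V\|_{H^{N-2}}$.*

*Proof.* We have $2\langle m\mathcal Q_VW,W\rangle=\langle\mathcal SW,W\rangle$, where

$$\mathcal S=[m,A(V)]+\big(A(V)+A(V)^*\big)m+2m\,\mathcal C_V .$$

The operator $A(V)+A(V)^*$ is multiplication by a linear function of $\nabla V$. Expand $V=\Pi_+V+\Pi_-V$ in Fourier modes. The mode $\eta$ of $\Pi_{\sigma''}V$ contributes to $\mathcal S$ the operator $e^{i\eta\cdot x}$ composed with a multiplier in $S^{2s}$. The seminorms of this multiplier are $\lesssim\Lambda(\eta)^{N/2+C}|\hat V(\eta)|$. We divide it by $-i\Phi$, where

$$\Phi=\sigma''\Lambda(\eta)+\sigma'\Lambda(\xi')-\sigma\Lambda(\xi'+\eta).$$

For any vectors $\xi_1,\xi_2$, write $\Lambda_i=\Lambda(\xi_i)$. Then $\Lambda_1\Lambda_2-|\xi_1||\xi_2|\ge\max_i\Lambda_i/(2\min_i\Lambda_i)$, and hence

$$\Lambda_1+\Lambda_2-\Lambda(\xi_1+\xi_2)=\frac{1+2(\Lambda_1\Lambda_2-\xi_1\cdot\xi_2)}{\Lambda_1+\Lambda_2+\Lambda(\xi_1+\xi_2)}\ge\frac1{4\min_i\Lambda_i}.$$

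It follows that $|\Phi|\ge1/(4\Lambda(\eta))$ for every choice of signs. As a function of $\xi'$, the symbol $1/\Phi$ therefore belongs to $S^0$ if $\sigma=\sigma'$, and to $S^{-1}$ otherwise. Its seminorms are polynomial in $\Lambda(\eta)$.

Take $a$ to be a multiple of $e^{i\eta\cdot x}$. Blocks with $|j-l|\le3$ are of type (D) when $\sigma=\sigma'$, and of type (S) otherwise. A block with $|j-l|\ge4$ vanishes unless $\Lambda(\eta)\gtrsim2^{\max(j,l)}$. It is therefore of type (S), at the cost of two more powers of $\Lambda(\eta)$.

Only a fixed number of seminorms has been used. The total size is thus

$$\lesssim\int\Lambda(\eta)^{N/2+C_0}|\hat V(\eta)|\,d\eta,$$

with $C_0$ absolute. For $N\ge2C_0+8$, this is $\lesssim\|V\|_{H^{N-2}}$. ∎

This fixes $N$.

## 7. Long-time regularity

*Proof of Theorem 1.3.* Define the modified energy

$$\mathcal E=\|W\|^2+\operatorname{Re}\big(\mathcal B_G(W,W)+\mathcal B_V(W,W)\big).$$

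We have $\|V\|_{H^{N-2}}\lesssim\|W\|\lesssim\mu\lesssim\delta$. By Lemma 6.2, $\mathcal E=(1+O(\delta))\|W\|^2$.

Differentiate $\mathcal E$ in time. By Lemmas 6.3 and 6.4, the linear parts of $W_t$ and $V_t$ cancel the middle term of (5.6). Four contributions of the corrections remain.

- The terms containing $W_t-LW$ are $O(\delta^2Y^2)$, by Lemma 6.2.
- The term containing $G_t$ is $O(\delta^2Y^2)$, by Lemma 6.3.
- By (5.3), $\|V_t-LV\|_{H^{N-2}}=\|W_t-LW\|_{H^{-2}}\lesssim\delta Y$. The term containing $V_t-LV$ is therefore $O(\delta Y\|W\|^2)=O(\delta^2Y^2)$.
- Differentiating a block in $s$ costs a factor $1+\max(j,l)$. These terms add up to $O(|\dot s|\,\delta\|W\|_+^2)$.

Since $\dot s=-C_*\delta^2$, we obtain

$$\frac{d\mathcal E}{dt}\le-2C_*\delta^2\big(\|W\|_+^2-\|W\|^2\big)+C\delta^2\big(\|W\|_+^2+\mu^2\big)+CC_*\delta^3\|W\|_+^2 .$$

Fix $C_*\ge C$, and take $\delta$ so small that $C\delta\le1$. The terms in $\|W\|_+^2$ then have a nonpositive sum, and

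$$\frac{d\mathcal E}{dt}\lesssim\delta^2\mu^2 .$$

From here on, implicit constants may depend on the fixed number $C_*$.

At $t=0$, (4.3) gives $Z_n=L^{n-1}Z_1+O(\epsilon^2)$ in $H^{N+1-n}$. Also $Z_1=-(h^{1/2}\nabla\cdot U,\ \nabla h-JU)$. Hence

$$\sum_{n=1}^N\|Z_n(0)\|_{\mathcal X_n}\lesssim\mu_0+\epsilon^2 .$$

So (4.4) holds initially, with room to spare, once $K$ is large. As long as it holds,

$$\|W(t)\|\lesssim\mu_0+\epsilon^2+\mu\,\delta\sqrt t .$$

Lemma 4.1 now gives

$$\sum_{n=1}^N\|Z_n\|_{\mathcal X_n}\lesssim\mu_0+\delta^2+\mu\,\delta\sqrt t,$$

$$\|\theta(Z)\|_{L^2\cap L^\infty}+\|Z\|_{\mathcal X_0}\lesssim\epsilon+\delta^2+\mu\,\delta\sqrt t .$$

Choose $K$ large, then $c_0$ small, and finally $\epsilon_0$ small. For $\delta^2t\le c_0$, both bounds in (4.4) improve by a factor of two, and $s(t)\ge-\frac12$. By continuity, (4.4) holds for as long as the $H^{N+1}$ solution exists, up to the time $c_0K^{-2}\epsilon^{-2}$.

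The solution cannot leave $H^{N+1}$ before that time. Indeed, $\|Z\|_{C^1_*}\lesssim\delta$, so $h$ stays near one. The standard energy estimate and the logarithmic Sobolev inequality [3] give

$$\frac d{dt}\|Z\|_{H^{N+1}}\lesssim\|\nabla Z\|_{L^\infty}\|Z\|_{H^{N+1}}\lesssim\|Z\|_{H^{N+1}}\log\big(e+\|Z\|_{H^{N+1}}\big).$$

This bound is finite on every finite time interval.

The estimates stated in the theorem follow from (4.4), from $[Z]\lesssim\delta$, and from $Z_1\in\mathcal X_1\subset L^2\cap L^\infty$. ∎

## References

[1] A. Babin, A. Mahalov and B. Nicolaenko, Global splitting and regularity of rotating shallow-water equations, *Eur. J. Mech. B Fluids* 16 (1997).

[2] H. Bahouri and J.-Y. Chemin, Équations de transport relatives à des champs de vecteurs non-lipschitziens et mécanique des fluides, *Arch. Rational Mech. Anal.* 127 (1994).

[3] H. Bahouri, J.-Y. Chemin and R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

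[4] J. R. Bennett, A theory of large-amplitude Kelvin waves, *J. Phys. Oceanogr.* 3 (1973).

[5] J. P. Boyd, The nonlinear equatorial Kelvin wave, *J. Phys. Oceanogr.* 10 (1980).

[6] J.-Y. Chemin, Régularité de la trajectoire des particules d'un fluide parfait incompressible remplissant l'espace, *J. Math. Pures Appl.* 71 (1992).

[7] Z. Chen and C. Xie, Shock formation for the 2D rotating shallow water equations with non-zero vorticity, arXiv:2502.20051.

[8] B. Cheng, P. Qu and C. Xie, Singularity formation and global existence of classical solutions for one dimensional rotating shallow water system, arXiv:1701.02576.

[9] B. Cheng and E. Tadmor, Long time existence of smooth solutions for the rapidly rotating shallow-water and Euler equations, *SIAM J. Math. Anal.* 39 (2008).

[10] B. Cheng and C. Xie, On the classical solutions of two dimensional inviscid rotating shallow water system, *J. Differential Equations* 250 (2011).

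[11] F. Colombini and N. Lerner, Hyperbolic operators with non-Lipschitz coefficients, *Duke Math. J.* 77 (1995).

[12] A. Del Zotto, L. Melzi and H. Xiang, Extended stability timescales for the 2D3C rotating stratified Boussinesq equations, arXiv:2610.37013.

[13] J.-M. Delort, Long-time Sobolev stability for small solutions of quasi-linear Klein–Gordon equations on the circle, *Trans. Amer. Math. Soc.* 361 (2009).

[14] A. Dutrifoy, A. Majda and S. Schochet, A simple justification of the singular limit for equatorial shallow-water dynamics, *Comm. Pure Appl. Math.* 62 (2009).

[15] P. Embid and A. Majda, Averaging over fast gravity waves for geophysical flows with arbitrary potential vorticity, *Comm. Partial Differential Equations* 21 (1996).

[16] F. Hou and H. Yin, Long time existence of smooth solutions to 2D compressible Euler equations of Chaplygin gases with non-zero vorticity, arXiv:2102.12038.

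[17] Y. Huang and C. Xie, Formation of singularity for the rotating shallow water system, arXiv:2008.03899.

[18] J. Hunter, M. Ifrim, D. Tataru and T. K. Wong, Long time solutions for a Burgers–Hilbert equation via a modified energy method, *Proc. Amer. Math. Soc.* 143 (2015).

[19] A. Ionescu and V. Lie, Long term regularity of the one-fluid Euler–Maxwell system in 3D with vorticity, *Adv. Math.* 325 (2018).

[20] H. Liu and E. Tadmor, Rotation prevents finite-time breakdown, *Physica D* 188 (2004); arXiv:math/0302012.

[21] J. Shatah, Normal forms and quadratic nonlinear Klein–Gordon equations, *Comm. Pure Appl. Math.* 38 (1985).

[22] T. Sideris, Formation of singularities in three-dimensional compressible fluids, *Comm. Math. Phys.* 101 (1985).

[23] T. Sideris, Delayed singularity formation in 2D compressible flow, *Amer. J. Math.* 119 (1997).

[24] T. Warn, Statistical mechanical equilibria of the shallow water equations, *Tellus* 38A (1986).

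[25] B. Yordanov and Q. S. Zhang, Finite time blow up for critical wave equations in high dimensions, *J. Funct. Anal.* 231 (2006).
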